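\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Sel}{\on{Sel}}
\newcommand{\Avg}{\on{Avg}}
\newcommand{\Vol}{\on{Vol}}
\newcommand{\Stab}{\on{Stab}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fb}{\mathfrak b}

\title{Hilbert $2$-class field towers of number fields\\ defined by binary forms}
\author{Claude}
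\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the entire Hilbert $2$-class field tower, finite or infinite, for most number fields $K$ defined by binary forms of large degree $n$ with fixed leading coefficient and prescribed ramification. Outside a set whose relative density is exponentially small in $n$, the tower is the compositum of $K$ with a pro-$2$ extension of $\Q$ that depends only on the completions of $K$. The same holds for maximal pro-$2$ extensions with restricted tame ramification. As applications, we show that every finite $2$-group generated by an involution and one further element is the tower group of a positive proportion of monogenic $S_n$-fields for suitable $n$, and that for every even $n\geq4$, every finite abelian $2$-group of exponent dividing $n$ is the $2$-class group of a positive proportion of them. No conjectural tail estimate is used.
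\end{abstract}

\section{Introduction}

\subsection{The descent theorem}

Gauss's genus theory says that every unramified quadratic extension of a quadratic field comes from a quadratic extension of $\Q$. Any number field $K$ acquires unramified extensions in this way, possibly non-abelian ones, whenever it absorbs the ramification of an extension of $\Q$. Siad~\cite{Siad2} and Swaminathan~\cite{Sw} measured the effect of this on the mean size of $\Cl(K)[2]$ for fields of even degree defined by binary forms. Both point to it as a main obstacle to describing $2$-class groups in even degree. This suggests the following question.

\begin{question*}
How much of the $2$-class group of a typical $S_n$-field with given ramification, and how much of its $2$-class field tower, comes from $\Q$?
\end{question*}

We prove that in large degree the answer is usually all of it. Let $S$ be a finite set of odd primes. Let $K_S$ be the maximal pro-$2$ extension of $K$ that is unramified outside $S$ and in which the real places split, so that $K_\varnothing$ is the Hilbert $2$-class field tower. Let $L_S$ be the compositum of all finite Galois $2$-extensions of $\Q$ contained in $K_S$. The field $L_S$ depends only on $S$ and on the algebras $K\otimes\Q_v$; see \S\ref{sec-local}. Our main result, made precise in \S\ref{sec-main}, is the following.

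\begin{theorem}\label{thm-rough}
Fix $f_0\neq0$, a finite set $S$ of odd primes, and a finite set $E$ of primes. Consider the fields $K$ whose rings of integers are defined by binary $n$-ic forms with leading coefficient $f_0$. Impose any admissible local conditions that allow even ramification only at primes of $E$. Then, when the forms are ordered by height, a proportion at least $1-2^{-n/2+o(n)}$ of them satisfy
$$K_S=K\cdot L_S,\qquad\text{and hence}\qquad \Gal(K_S/K)\simeq\Gal(L_S/\Q).$$
\end{theorem}

One can view Theorem~\ref{thm-rough} as a Lefschetz theorem for pro-$2$ fundamental groups. A random divisor of large degree on $\mathbb P^1_\Z$ has the same pro-$2$ fundamental group as $\on{Spec}\Z$, once the latter is given the orbifold structure that records the multiple fibers of the divisor.

\subsection{Relation to earlier work}

The mean size of $\Cl(K)[2]$ for fields defined by binary forms was bounded by Ho--Shankar--Varma~\cite{HSV} in odd degree. With the leading coefficient fixed, it was determined by Bhargava--Hanke--Shankar~\cite{BHS} for cubic forms, and bounded by Siad~\cite{Siad1,Siad2} for monic forms and by Swaminathan~\cite{Sw} in general. These results concern the number of generators of the tower group. In particular, they show that the tower is usually trivial when no prime is evenly ramified. Theorem~\ref{thm-rough} also controls the relations, so it identifies the tower when it is nontrivial. It allows wild ramification at $2$, which is excluded in~\cite{Siad2,Sw} and is essential for Corollary~\ref{cor-ozaki} below. Our analytic inputs are Siad's orbit count and the squarefree sieve of Bhargava--Shankar--Wang~\cite{BSW}, both of which are also used in~\cite{Sw}.

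Ozaki~\cite{Oz} proved that every finite $p$-group is the $p$-class tower group of some number field; see also Hajir--Maire--Ramakrishna~\cite{HMR}. A key step there is to find cyclic base changes of degree $p$ that preserve a given finite tower group. The resulting fields are built as chains of such extensions. Our fields have no proper subfield other than $\Q$, they have positive density, and their towers may be infinite. In a related direction, Siad announces in~\cite[\S1]{Siad1} the existence of infinitely many fields with prescribed $2\Cl[2^\infty]$ in each even degree at least $6$.

\subsection{Main results}\label{sec-main}

\subsubsection{Notation and setup}

We use the families and the ordering of~\cite{Sw}. Fix $n\geq3$, $f_0\neq0$, and a signature $(r_1,r_2)$. Put $r=r_1+r_2$, so that $r\geq n/2$. For a binary $n$-ic form $F$ with $F(1,0)=f_0$, let $R_F$ be the associated ring. It is an order in $K=K_F=\Q(\theta)$, where $F(\theta,1)=0$. We count integral forms up to the substitutions $x\mapsto x+uy$ with $u\in\Z$. The height of $F$ is $\max_i|c_i|^{1/i}$, where $x^n+c_2x^{n-2}+\cdots+c_n$ is the characteristic polynomial of the trace-zero part of $f_0\theta$.

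A prime $p$ is \emph{evenly ramified} if all ramification indices above $p$ are even. An \emph{admissible family} $\Sigma$ consists of the integral forms of signature $(r_1,r_2)$ that lie in a given set $\Sigma_p$ for every $p$, where:
\begin{itemize}[leftmargin=15pt,itemsep=0pt]
\item $\Sigma_p$ is a nonempty, open and closed, translation-invariant set of forms over $\Z_p$ with leading coefficient $f_0$ for which $R_F$ is maximal;
\item for all large $p$, the set $\Sigma_p$ contains every form whose discriminant is not divisible by $p^2$, and no evenly ramified form.
\end{itemize}
An admissible family has positive density, and $100\%$ of its members have Galois group $S_n$. We discard the other members. We write $\Avg_\Sigma$ for the limit superior, as $X\to\infty$, of the mean over forms of height less than $X$.

We need four invariants of $K$, all determined by its completions. When they appear in a bound for a family, they stand for their maxima over the family.
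\begin{itemize}[leftmargin=15pt,itemsep=0pt]
\item $k$ is the number of evenly ramified primes.
\item $s$ is the number of primes of $K$ above $S'$. Here $S'=S$ if $n$ is even, and $S'$ is the union of $S$ and the set of odd primes dividing $f_0$ if $n$ is odd.
\item $h=\#H^2(\Delta_2,\F_2)$, where $\Delta_2$ is the finite group defined in \S\ref{sec-local}. We have $h=1$ unless $2$ is evenly ramified, and always $h\leq2^{\lambda(\lambda+1)/2}$, where $2^\lambda\,\|\,n$.
\item $t\leq k$ is the dimension of the kernel of the \emph{R\'edei map}, defined as follows. The $2$-part of the genus group of $K$ (see~\cite{Fr}; we use the wide version) is $\Gal(L_\varnothing/\Q)^{\rm ab}$, a quotient of $\Cl(K)[2^\infty]$. The products $d$ of distinct evenly ramified primes form a $k$-dimensional subspace of $\Q^\times/\Q^{\times2}$. The R\'edei map sends $d$ to the genus of the ideal $\fb_d$ with $\fb_d^2=(d)$.
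\end{itemize}

\subsubsection{Statements of results, part $(i)$: towers}

Since $K$ has no quadratic subfield, the map $\Gal(K_S/K)\to\Gal(L_S/\Q)$ is surjective. Let $\cN$ be its kernel, and put
$$\delta_S(K)=\#\Hom(\cN,\F_2)^{\Gal(K_S/K)}.$$
A pro-$2$ group acting on a nonzero discrete $\F_2$-vector space has a nonzero fixed vector. Hence $\delta_S(K)=1$ if and only if $K_S=KL_S$.

\begin{theorem}\label{thm-tower}
For every admissible family $\Sigma$ and every finite set $S$ of odd primes,
$$\Avg_\Sigma\,\delta_S(K)\leq1+h\cdot2^{\,2k+s+4-r}.$$
In particular, $K_S=KL_S$ outside a subset of upper relative density at most $h\cdot2^{\,2k+s+4-r}$.
\end{theorem}

For example, if $k=0$ and $r_1>0$, then $L_S=\Q_S$. So most such fields of large degree have the same tame pro-$2$ Galois group, for a given $S$, as $\Q$ itself. With $S=\varnothing$, the theorem transfers the tower of any Galois $2$-extension of $\Q$ to $S_n$-fields.

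\begin{corollary}\label{cor-transfer}
Let $B/\Q$ be a finite Galois $2$-extension, with Hilbert $2$-class field tower $B_\varnothing$. For every sufficiently large even multiple $n$ of $[B:\Q]$, a positive proportion of monic integer polynomials of degree $n$ define monogenic $S_n$-fields $K$ with $\Gal(K_\varnothing/K)\simeq\Gal(B_\varnothing/\Q)$.
\end{corollary}

\begin{corollary}\label{cor-ozaki}
Let $P$ be a finite $2$-group.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=22pt,itemsep=0pt]
\item Suppose that $P$ is generated by an involution and one further element. Then for infinitely many $n$, a positive proportion of monic integer polynomials of degree $n$ define monogenic $S_n$-fields with $2$-class tower group $P$.
\item For arbitrary $P$ and infinitely many $n$, a positive proportion of them define monogenic $S_n$-fields whose $2$-class field tower is finite and contains a field with $2$-class tower group $P$.
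\end{enumerate}
\end{corollary}

Thus finite towers of arbitrarily large length occur with positive density. Part (b) also gives a new proof of Ozaki's theorem for $p=2$.

\subsubsection{Statements of results, part $(ii)$: class groups}

Let $\mathcal P_K$ be the \emph{principal genus}, that is, the kernel of $\Cl(K)[2^\infty]\to\Gal(L_\varnothing/\Q)^{\rm ab}$. For this abelian part of the problem, only $t$ matters, and our bound is sharp up to a constant factor.

\begin{theorem}\label{thm-genus}
Let $n\geq4$ be even. For every admissible family $\Sigma$,
$$\Avg_\Sigma\,\#\mathcal P_K[2]\leq1+(2^{t+2}+8)\,2^{-r}.$$
On the other hand, every $S_n$-field $K$ satisfies $\#\mathcal P_K[2]\geq2^{\,t(K)+1-r}$.
\end{theorem}

So the $2$-class group equals the genus group with probability tending to $1$ as $r-t\to\infty$, and it never does when $t(K)\geq r$.

\begin{corollary}\label{cor-abelian}
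Let $n\geq4$ be even, let $f_0\neq0$, and fix a signature with $r\geq4$. Let $C$ be a finite abelian $2$-group whose exponent divides $n$. Then a positive proportion of the binary $n$-ic forms with this signature and leading coefficient define the ring of integers of an $S_n$-field $K$ with $\Cl(K)[2^\infty]\simeq C$.
\end{corollary}

\subsection{Comparison with class group heuristics}

For quadratic fields, Gerth~\cite{Ge} proposed that the Cohen--Lenstra heuristics hold at $2$ after passing to the principal genus; see Smith~\cite{Sm} for the proof in the imaginary case. Theorem~\ref{thm-genus} shows that in higher even degree the principal genus is still subject to local influence, through the R\'edei map. Any heuristic for it must take $t$ into account. The non-abelian heuristics of Liu--Wood--Zureick-Brown~\cite{LWZ} and Sawin--Wood~\cite{SW} concern primes that do not divide the order of the Galois group, so they do not cover $2$-towers of $S_n$-fields. Theorem~\ref{thm-tower} says what an extension of them must predict in large degree.

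The restriction on $s$ in Theorem~\ref{thm-tower} is of the right size. If $K$ has $s$ primes above $S$, then class field theory shows that $\Gal(K_S/K)$ needs at least $s-r$ generators, while $\Gal(L_S/\Q)$ needs at most $\#S+k+1$.

Our results give the limiting distribution only as $n\to\infty$. For fixed $n$ we do not determine the distribution on the exceptional set, and we do not prove the Cohen--Lenstra--Martinet--Malle conjecture.

\subsection{Method of proof}

No parametrization is known for the class groups of the layers of the tower, and we do not count them. In \S\ref{sec-descent}, we show that a failure of $K_S=KL_S$, at any depth, produces a nonzero element of a single Selmer group $\Sel$ over $\Q$. This is in the spirit of Stallings's criterion~\cite{St}, by which $H^1$ and $H^2$ detect isomorphisms on all nilpotent quotients.

The elements of $\Sel$ do not correspond to the orbits that we can count, but those of its Poitou--Tate dual $\Sel^*$ do, as we explain in \S\ref{sec-orbits}. Duality gives $\#\Sel^*=m\cdot\#\Sel$ for an explicit $m$ of size roughly $2^r$. In \S\ref{sec-proofs}, we show that the mean of $\#\Sel^*$ exceeds $m$ by very little, which forces $\Sel$ to vanish most of the time. Only an upper bound is needed, so the tail estimate conjectured in~\cite{Siad1,Siad2,Sw} plays no role. The explicit $2$-adic mass computations of those papers are replaced by a Gauss sum estimate that holds for any ramification at $2$.

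\section{Descent to a Selmer group over $\Q$}\label{sec-descent}

Let $K$ be an $S_n$-field, and let $\Omega$ be the set of its embeddings into $\overline\Q$. We use the Galois modules
$$M=\F_2^\Omega,\qquad M_0=\ker(\text{sum}\colon M\to\F_2),\qquad\Mb=M/\F_2,$$
where $\F_2\subset M$ is the line of constant functions. The module $M$ is self-dual, and $M_0$ is dual to $\Mb$. For a field $\Lambda\supset\Q$, Shapiro's lemma gives
$$H^1(\Lambda,M)=H^1(K\otimes\Lambda,\F_2)=(K\otimes\Lambda)^\times/(K\otimes\Lambda)^{\times2}.$$
Put $D=\Q_2/\Z_2$, and identify $\F_2$ with $D[2]$. Then $\Mb=(D^\Omega/D)[2]$.

\subsection{Local conditions}\label{sec-local}

For a place $v$ of $\Q$, let $I_v\subset G_v$ be inertia and decomposition groups, with $I_\infty=G_\infty$. Let $J_v$ be the subgroup generated by the stabilizers $\Stab_{I_v}(x)$ for $x\in\Omega$. It is open in $I_v$ and normal in $G_v$. These stabilizers are conjugate to the inertia groups of $K$ above $v$. Hence $L_S$ is the maximal pro-$2$ extension of $\Q$ on which $J_v$ acts trivially for every $v\notin S$. Put
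$$\Gamma_v=G_v/J_v,\qquad\Delta_v=I_v/J_v,\qquad\Omega_v=J_v\backslash\Omega.$$

The finite group $\Delta_v$ acts freely on $\Omega_v$, so its order divides every ramification index above $v$. Thus $H^2(\Delta_p,\F_2)=0$ unless $p$ is evenly ramified. For odd $p$, a Sylow $2$-subgroup of $\Delta_p$ is cyclic, so $\#H^2(\Delta_p,\F_2)\leq2$. A group of order $2^j$ has a presentation with $j(j+1)/2$ relations, and restricting to a Sylow subgroup gives the bound on $h$ stated in \S\ref{sec-main}.

For $C=\F_2$ or $C=D$, we have
\begin{equation}\label{eq-inv}
(C^\Omega/C)^{J_v}=C^{\Omega_v}/C.
\end{equation}
Indeed, suppose that $\sigma a-a$ is a constant function for every $\sigma\in J_v$. If $\sigma$ fixes some $x\in\Omega$, then evaluating at $x$ shows that the constant is $0$. Such $\sigma$ generate $J_v$, so $a$ is $J_v$-invariant.

By~\eqref{eq-inv} and inflation--restriction, we may define
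$$U_v=\ker\big(H^1(G_v,\Mb)\to H^1(J_v,\Mb)\big)=H^1(\Gamma_v,\F_2^{\Omega_v}/\F_2).$$
For a prime $p$, let $\partial\colon U_p\to H^2(\Gamma_p,\F_2)$ be the connecting map. Let $U_p^{\rm ab}$ be the kernel of its composite with $H^2(\Gamma_p,\F_2)\to H^2(\Gamma_p,D)$.

\begin{lemma}\label{lem-local}
The group $U_p^{\rm ab}$ contains the image of the unramified classes in $H^1(K\otimes\Q_p,\F_2)$. Moreover,
$$\#U_p^{\rm ab}=\#H^0(\Q_p,\Mb)\qquad\text{and}\qquad\#U_p=\#H^0(\Q_p,\Mb)\cdot\#H^2(\Delta_p,\F_2)^{\rm Frob}.$$
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_p$, $\Delta=\Delta_p$, and $M'=\F_2^{\Omega_p}$. Since $M'$ is free over $\F_2[\Delta]$, we have $H^1(\Delta,M'/\F_2)\simeq H^2(\Delta,\F_2)$. The group $\Gamma/\Delta=\widehat\Z$ has cohomological dimension $1$, and its $H^0$ and $H^1$ on a finite module have equal orders. Inflation--restriction now gives the formula for $\#U_p$.

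Freeness also gives $H^i(\Gamma,M')=H^i(\widehat\Z,M^{I_p})$. So $H^2(\Gamma,M')=0$, and $H^1(\Gamma,M')$ is the group of unramified classes, which has the same order as $H^0(\Gamma,M')$. Hence $\partial$ is surjective, and its kernel is the image of the unramified classes. The exact sequence
$$0\to\F_2\to H^0(\Gamma,M')\to H^0(\Q_p,\Mb)\to H^1(\Gamma,\F_2)\to H^1(\Gamma,M')\to\ker\partial\to0$$
gives $\#\ker\partial=2\,\#H^0(\Q_p,\Mb)/\#H^1(\Gamma,\F_2)$. Finally, $H^1(\Gamma,D)\simeq D\oplus C$ for a finite group $C$. Thus $\#H^1(\Gamma,\F_2)=2\,\#C[2]$, while the kernel of $H^2(\Gamma,\F_2)\to H^2(\Gamma,D)$ is $C/2C$. The formula for $\#U_p^{\rm ab}$ follows.
\end{proof}

We treat two systems of local conditions $W_v\subset H^1(\Q_v,\Mb)$ in parallel. In both, $W_\infty=U_\infty$.
\begin{itemize}[leftmargin=15pt,itemsep=0pt]
\item \emph{The tower case.} Take $W_p=H^1(\Q_p,\Mb)$ for $p\in S'$, and $W_p=U_p$ otherwise.
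\item \emph{The abelian case.} Here $n$ is even and $S=\varnothing$. Take $W_p=U_p^{\rm ab}$ for every $p$.
\end{itemize}
Let $\Sel\subset H^1(\Q,\Mb)$ be the resulting Selmer group. Put $\kappa_p=\#W_p/\#H^0(\Q_p,\Mb)$ and $\kappa=\prod_p\kappa_p$. For $p\in S'$, local duality and the local Euler characteristic formula give $\kappa_p=\#H^0(\Q_p,M_0)$. This is at most $2^g$, where $g$ is the number of primes of $K$ above $p$. Together with Lemma~\ref{lem-local}, this shows that $\kappa_p\geq1$ for all $p$, and that
\begin{equation}\label{eq-kappa}
\kappa\leq h\cdot2^{k+s}\ \text{ in the tower case,}\qquad\kappa=1\ \text{ in the abelian case.}
\end{equation}

\subsection{Construction of a Selmer element}

\begin{proposition}\label{prop-descent}
In the tower case, $\delta_S(K)\leq\#\Sel$. In the abelian case, $\#\mathcal P_K[2]\leq\#\Sel$.
\end{proposition}

\begin{proof}
Write $L=L_S$ and $\mathcal G=\Gal(L/\Q)$. The image of $G_L$ in $S_n$ is normal of $2$-power index, so it contains $A_n$. The group $A_n$ is transitive and has no subgroup of index $2$. Hence $K\otimes L=KL$ and $H^0(L,\Mb)=0$. It follows that restriction is an isomorphism
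\begin{equation}\label{eq-res}
H^1(\Q,\Mb)\xrightarrow{\ \sim\ }H^1(L,\Mb)^{\mathcal G},
\end{equation}
and that there is an exact sequence of $\mathcal G$-modules
\begin{equation}\label{eq-seq}
0\to H^1(L,\F_2)\to H^1(KL,\F_2)\to H^1(L,\Mb).
\end{equation}

Let $\varphi\in\Hom(\cN,\F_2)$ be invariant under $\Gal(K_S/K)$. Since $\cN=\Gal(K_S/KL)$, we may regard $\varphi$ as an element of $H^1(KL,\F_2)^{\mathcal G}$. By~\eqref{eq-res}, its image in $H^1(L,\Mb)$ descends to a unique class $c(\varphi)\in H^1(\Q,\Mb)$.

Suppose that $c(\varphi)=0$. By~\eqref{eq-seq}, $\varphi$ comes from a unique character $\eta\in H^1(L,\F_2)$, which is therefore $\mathcal G$-invariant. The field cut out by $\eta$ is then a Galois pro-$2$ extension of $\Q$ contained in $K_S$. By the definition of $L$, we get $\eta=0$. So $\varphi\mapsto c(\varphi)$ is injective.

Now let $v\notin S$, so that $J_v\subset G_L$. By Shapiro's lemma, $H^1(J_v,M)$ is the sum of the groups $\Hom(\Stab_{I_v}(x),\F_2)$, where $x$ runs over representatives of the $J_v$-orbits on $\Omega$. The components of $\varphi|_{J_v}$ are the restrictions of $\varphi$ to inertia groups of $KL$ above $v$. These vanish because $K_S/K$ is unramified there. Thus $c(\varphi)$ is trivial on $J_v$, and so it lies in $U_v$. This proves the first assertion.

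In the abelian case, the dual of $\mathcal P_K$ is the group of restrictions to $\cN$ of characters $\chi\colon\Gal(K_\varnothing/K)\to D$. So it suffices to show that if $\varphi=\chi|_\cN$ is killed by $2$, then $c(\varphi)$ lies in $U_p^{\rm ab}$ for every $p$. Regard $\chi$ as an element of $H^1(\Q,D^\Omega)$. The images of $\chi$ and $c(\varphi)$ in $H^1(\Q,D^\Omega/D)$ agree over $L$. They are therefore equal, since $H^0(L,D^\Omega/D)=0$. As $\chi$ is unramified, its localization at $p$ is inflated from $H^1(\Gamma_p,D^{\Omega_p})$. By~\eqref{eq-inv} and the injectivity of inflation, the two images already agree in $H^1(\Gamma_p,D^{\Omega_p}/D)$. The connecting map to $H^2(\Gamma_p,D)$ kills the image of $\chi$, so it kills that of $c(\varphi)$.
\end{proof}

\subsection{The dual Selmer group}

Let $Y_v\subset H^1(\Q_v,M_0)$ be the annihilator of $W_v$ under local duality, and let $\Sel^*\subset H^1(\Q,M_0)$ be the corresponding Selmer group. For a class $y$ with coefficients in $M_0$, let $\alpha_y$ be the square class given by its image in $H^1(-,M)$. Its norm is a square. The annihilator of the unramified characters of a local field is the group of unit classes. So Lemma~\ref{lem-local} shows that
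\begin{equation}\label{eq-unit}
\alpha_y\text{ is represented by a unit of }\mathcal O_K\otimes\Z_p\text{ for every }y\in Y_p.
\end{equation}

Put $\mu_v=\#Y_v/\#H^0(\Q_v,M_0)$. Put $\epsilon=\#H^0(\Q,M_0)$, which is $2$ for even $n$ and $1$ for odd $n$.

\begin{lemma}\label{lem-GW}
We have $\#\Sel^*=m\cdot\#\Sel$, where $m=\epsilon\prod_v\mu_v=\epsilon\,2^{r-1}/\kappa$.
\end{lemma}

\begin{proof}
The Greenberg--Wiles formula~\cite[(8.7.9)]{NSW} states that
$$\frac{\#\Sel^*}{\#\Sel}=\frac{\#H^0(\Q,M_0)}{\#H^0(\Q,\Mb)}\prod_v\mu_v,$$
and $H^0(\Q,\Mb)=0$. The local Euler characteristic formula gives $\mu_p=1/\kappa_p$ for odd $p$, and $\mu_2=2^{n-1}/\kappa_2$. If $r_1>0$, then $U_\infty=0$, so $Y_\infty=H^1(\R,M_0)$ has order $2^{r_1-1}$, while $\#H^0(\R,M_0)=2^{r-1}$. If $r_1=0$, then $Y_\infty=0$ and $\#H^0(\R,M_0)=2^{r_2}$. In both cases $\mu_\infty=2^{-r_2}$. Since $n-r_2=r$, the lemma follows.
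\end{proof}

\section{Orbits over local and global fields}\label{sec-orbits}

From now on, $K=K_F$ for a form $F$ in an admissible family. Let $f$ be the characteristic polynomial of $\vartheta=f_0\theta$, and let $\Lambda$ be $\Q$ or a completion of $\Q$. For $y\in H^1(\Lambda,M_0)$, define a quadratic space $Q_y$ by giving $K\otimes\Lambda$ the bilinear form
$$(u,u')\mapsto\on{Tr}\big(\alpha_y\,uu'/f'(\vartheta)\big).$$
Its determinant is $(-1)^{\lfloor n/2\rfloor}$ modulo squares, and multiplication by $\vartheta$ is self-adjoint. The space $Q_y$ is unchanged if we replace $\vartheta$ by $a^2\vartheta+a'$ with $a\in\Q^\times$ and $a'\in\Q$.

We recall the orbit parametrization over a field (see~\cite[\S2]{BGW} and~\cite[\S2]{Siad2}). Let $A$ be a symmetric matrix of determinant $(-1)^{\lfloor n/2\rfloor}$. The $\on{SO}_A(\Lambda)$-orbits of $A$-self-adjoint operators with characteristic polynomial $f$ are in bijection with the classes $y\in H^1(\Lambda,M_0)$ such that $Q_y\simeq A$. The bijection is compatible with field extension, and each stabilizer is $H^0(\Lambda,M_0)$. A rational orbit, or its class $y$, is \emph{distinguished} if $\alpha_y\in\Q^\times K^{\times2}$.

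\subsection{Orbits at odd primes}

\begin{lemma}\label{lem-odd}
Let $p$ be odd and $y\in Y_p$. Then $Q_y$ contains a unimodular $\Z_p$-lattice that is stable under $\vartheta$.
\end{lemma}

\begin{proof}
If $p\in S'$, then $y=0$, and $\Z_p[\vartheta]$ is such a lattice. Otherwise, take $\alpha_y$ to be a unit, using~\eqref{eq-unit}. If $p\nmid f_0$, then $\Z_p[\vartheta]$ is the maximal order, and it is again such a lattice.

In the remaining case $n$ is even, and we use the distinguished square root of the inverse different from~\cite{Sw}. Let $I_F=R_F+\theta R_F$. The inverse different is $F_x(\theta,1)^{-1}I_F^{n-2}$ (see~\cite[\S\S2.1--2.2]{Sw}), and $f'(\vartheta)=f_0^{n-2}F_x(\theta,1)$. Hence the fractional ideal $(f_0I_F)^{(n-2)/2}\otimes\Z_p$ is unimodular in $Q_y$.
\end{proof}

For odd $p$, unimodular $\Z_p$-lattices are classified by rank and determinant. So, by Hilbert reciprocity and the Hasse--Minkowski theorem, the space $Q_y$ for $y\in\Sel^*$ is determined by its signature. It is isometric to one of the matrices $\on{diag}(1,\dots,1,-1,\dots,-1)$ of determinant $(-1)^{\lfloor n/2\rfloor}$. We denote the set of these matrices by $\mathcal A$.

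\subsection{Orbits at $2$ and at infinity}

For $y\in H^1(\Q_v,M_0)$, let $w_v(y)\in\{\pm1\}$ be the ratio of the Hasse invariants of $Q_y$ and $Q_0$. Let $\beta_v$ be the mean of $w_v$ over $Y_v$.

\begin{proposition}\label{prop-gauss}
We have $|\beta_2|\leq4\kappa_2\,2^{-n/2}$ and $|\beta_\infty|\leq2^{1-r_1/2}$. Hence $|\beta_2\beta_\infty|\leq8\kappa\,2^{-r}$.
\end{proposition}

\begin{proof}
We use two properties of the Weil index $\gamma$ from~\cite{We}. For spaces of equal rank and determinant, the ratio of the Weil indices is the ratio of the Hasse invariants. For forms of rank one over a local field,
$$\gamma(\alpha a)\,\gamma(\alpha'a)=\gamma(a)\,\gamma(\alpha\alpha'a)\,(\alpha,\alpha'),$$
where $(\ ,\ )$ is the Hilbert symbol. Apply the second property to each factor of $K\otimes\Q_v$, with the additive character obtained by composing with the trace. This gives
$$w_v(y+z)=w_v(y)\,w_v(z)\,(\alpha_y,\alpha_z),$$
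where the last factor is the Hilbert pairing of $K\otimes\Q_v$. Let $\rho$ be the rank of this pairing on $Y_v$. Then
$$\beta_v^2=\frac1{(\#Y_v)^2}\sum_{z\in Y_v}w_v(z)\sum_{y\in Y_v}(\alpha_y,\alpha_z)\leq2^{-\rho}.$$

Let $v=\infty$. The bound is trivial if $r_1=0$. If $r_1>0$, then $Y_\infty$ is the space of even-weight vectors in $\F_2^{r_1}$ with the dot product, so $\rho\geq r_1-2$.

Let $v=2$, and let $g$ be the number of primes of $K$ above $2$. The Hilbert pairing is nondegenerate on $H^1(\Q_2,M)$, which has dimension $n+2g$. Let $Z\subset H^1(\Q_2,M)$ be the preimage of $W_2$. The maps $M_0\to M$ and $M\to\Mb$ are dual to each other, so the image of $Y_2$ in $H^1(\Q_2,M)$ is $Z^\perp$. The exact sequence
$$0\to\F_2\to H^0(\Q_2,M)\to H^0(\Q_2,\Mb)\to H^1(\Q_2,\F_2)\to H^1(\Q_2,M)\to H^1(\Q_2,\Mb)$$
shows that the last map has kernel of order $2^{g+2}/\#H^0(\Q_2,\Mb)$. Thus $\#Z\leq2^{g+2}\kappa_2$. The radical of the pairing on $Z^\perp$ lies in $Z$, so
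$$\rho\geq n+2g-2\dim Z\geq n-4-2\log_2\kappa_2.$$
The final assertion follows because $(n+r_1)/2=r$ and $\kappa_2\leq\kappa$.
\end{proof}

\subsection{Distinguished orbits}

\begin{proposition}\label{prop-dist}
The group $\Sel^*$ has at most $\epsilon\,2^{t+1}$ distinguished elements.
\end{proposition}

\begin{proof}
If $n$ is odd, then $M=M_0\oplus\F_2$, and only $0$ is distinguished. So let $n$ be even. Let $\iota\colon\Q^\times/\Q^{\times2}\to H^1(\Q,M_0)$ be induced by $\F_2\subset M_0$. The map $y\mapsto\alpha_y$ has kernel of order $2$. Hence the elements of $\Sel^*$ of the form $\iota(d)$ with $d>0$ have index at most $4$ in the group of distinguished elements of $\Sel^*$. Let $\iota(d)$ be such an element, with $d$ squarefree. By~\eqref{eq-unit}, every prime dividing $d$ is evenly ramified. It suffices to show that $d$ lies in the kernel of the R\'edei map.

Let $\psi\colon\Gal(L_\varnothing/\Q)\to D$ be a character, and let $p$ be a prime. Then $\psi_p$ factors through $\Gamma_p$, and its restriction $\psi_w$ to $K_w$ is unramified for each $w\mid p$. Choose unramified characters $\chi_w$ with $2\chi_w=\psi_w$, and represent them by a cocycle $a\colon\Gamma_p\to D^{\Omega_p}\subset D^\Omega$. Since $D^{\Omega_p}$ is divisible, we can change $a$ by a coboundary so that $2a(\sigma)$ is the constant function $\psi_p(\sigma)$ for every $\sigma$. Then $a$ modulo constants takes values in $\F_2^{\Omega_p}/\F_2$, and it defines a class $c_p\in U_p^{\rm ab}\subset W_p$.

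The sum map $\Mb\to\F_2$ is dual to the inclusion $\F_2\subset M_0$. It sends $c_p$ to the quadratic character
$$\sum_{x\in\Omega}a_x-\frac n2\psi_p=\sum_{w\mid p}\on{cor}\chi_w-\frac n2\psi_p.$$
Since $\iota(d)$ is orthogonal to $c_p$, this character vanishes at $d$ when viewed as a character of $\Q_p^\times$. Under local class field theory, corestriction is restriction from $K_w^\times$ to $\Q_p^\times$. Also $\chi_w(d)=2\chi_w(\fb_d)=\psi_w(\fb_d)$. Therefore
$$\sum_{w\mid p}\psi_w(\fb_d)=\frac n2\,\psi_p(d).$$
Now sum over $p$. The right-hand side sums to $0$ by Artin reciprocity, since $d>0$. So every genus character vanishes on $\fb_d$.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{Counting forms and integral orbits}

Put $e=n(n+1)/2-1$. Each class of forms has a unique representative whose $x^{n-1}y$-coefficient $b$ lies in $[0,n|f_0|)$. Fix $b$, and let $\Sigma_{v,b}$ be the corresponding slice of the local condition at $v$. The number of forms in $\Sigma$ with this $b$ and height less than $X$ is
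\begin{equation}\label{eq-forms}
\Vol\big((\Sigma_{\infty,b})_X\big)\prod_p\Vol(\Sigma_{p,b})+o(X^e),
\end{equation}
where the subscript $X$ restricts to height less than $X$. This is the squarefree sieve of~\cite{BSW}, carried over to any leading coefficient in~\cite[\S4.1]{Sw}. Its only input is a known tail estimate for forms at large primes, so it allows any open and closed condition at $2$.

Let $A$ be a symmetric integer matrix of determinant $(-1)^{\lfloor n/2\rfloor}$. Let $G=\on{SO}_A$, and let $V$ be the space of $A$-self-adjoint operators of trace zero. The height of $T\in V(\R)$ is that of its characteristic polynomial. Call $T\in V(\Q)$ \emph{generic} if it is not distinguished and its characteristic polynomial has Galois group $S_n$. We use the following count, on which the main theorems of~\cite{Sw} also rest.

\begin{theorem}[Siad; {\cite[\S\S4--7]{Siad1}, \cite[\S\S3--6]{Siad2}}]\label{thm-siad}
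Let $\cY_\infty\subset V(\R)$ be a $G(\R)$-invariant union of connected components of the locus of nonzero discriminant. Let $\phi\colon V(\widehat\Z)\to[0,1]$ be locally constant and $G(\widehat\Z)$-invariant. Then
$$\sum_{\substack{T\in G(\Z)\backslash(V(\Z)\cap(\cY_\infty)_X)\\T\text{ generic}}}\frac{\phi(T)}{\#\Stab_{G(\Z)}(T)}\leq\Vol\big(G(\Z)\backslash(\cY_\infty)_X\big)\int_{V(\widehat\Z)}\phi+o(X^e),$$
where the volume is also weighted by inverse orders of stabilizers.

Moreover, fix an invariant top-degree form $dg$ on $G$ over $\Q$. There is a constant $c_0\in\Q^\times$ such that, at every place $v$ and for every local section $f\mapsto T_f$ of the characteristic polynomial map over separable polynomials, the map $(g,f)\mapsto gT_f$ pulls $dT$ back to $|c_0|_v\,dg\,df$.
\end{theorem}

\subsection{Sieving to dual Selmer elements}

\begin{theorem}\label{thm-selmer}
In both the tower case and the abelian case, $\Avg_\Sigma\,\#\Sel\leq1+\kappa\,(2^{t+2}+8)\,2^{-r}$.
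\end{theorem}

\begin{proof}
By Krasner's lemma, the algebra $K\otimes\Q_p$ is locally constant on the compact set $\Sigma_p$. After splitting $\Sigma$ into finitely many admissible families, we may assume that this algebra is constant at $2$, at the primes of $S'$, and at every prime where even ramification is allowed. Then $t$, $\kappa$, $m$, and all the $\mu_v$ are constant on the family. It also suffices to treat one nonempty slice $b$ at a time.

\smallskip\noindent\emph{Step 1: integral representatives.}
Let $f$ now denote the characteristic polynomial of
$$\vartheta_1=4^jn^2(\vartheta+b/n)\in\Z[\vartheta],$$
which has trace zero. The integer $j\geq0$ is chosen below. On our slice, $F\mapsto f$ is an invertible affine map over $\Q$ that multiplies heights by a constant. By the product formula, we may use $f$ in place of $F$ in~\eqref{eq-forms}.

Fix $A\in\mathcal A$. Let $\cY_v\subset V(\Q_v)$ be the set of operators whose characteristic polynomial comes from $\Sigma_{v,b}$ and whose class lies in $Y_v$. The class of an operator is locally constant, and $Y_v$ depends only on $K\otimes\Q_v$. So $\cY_v$ is open and closed in the locus of nonzero discriminant. By \S\ref{sec-orbits}, the non-distinguished elements $y\in\Sel^*$ with $Q_y\simeq A$ correspond to the generic $G(\Q)$-orbits that lie in every $\cY_v$.

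We claim that every $G(\Q_p)$-orbit in $\cY_p$ meets $V(\Z_p)$. For odd $p$ this follows from Lemma~\ref{lem-odd}, because $G(\Q_p)$ acts transitively on unimodular lattices. For $p=2$, note that $\Sigma_{2,b}$ is a compact set of separable forms. Above each form there are finitely many orbits, and each extends to a continuous local section. So for $j=0$ all these orbits meet one bounded subset of $V(\Q_2)$. The claim therefore holds for large $j$, and we fix a $j$ that works for every $A\in\mathcal A$.

\smallskip\noindent\emph{Step 2: weights.}
We pass from integral to rational orbits by the usual weighting (compare~\cite{BSW2}). For $T\in\cY_p\cap V(\Z_p)$, put
$$\phi_p(T)=1\big/\#\{g\in G(\Z_p)\backslash G(\Q_p):gT\in V(\Z_p)\},$$
and put $\phi_p=0$ elsewhere. The group $G$ acts properly on the locus of nonzero discriminant, so the set in the denominator is finite and $\phi_p$ is locally constant. Let $\phi=\prod_p\phi_p$, and let $\mathbb A_f$ be the ring of finite ad\`eles. By Step 1, every rational $T$ lying in all $\cY_p$ satisfies
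$$\sum_{g\in G(\widehat\Z)\backslash G(\mathbb A_f)}\phi(gT)=1.$$
Write $G(\mathbb A_f)=\bigsqcup_iG(\widehat\Z)\,g_i\,G(\Q)$, a finite union, and put $G_i=G(\Q)\cap g_i^{-1}G(\widehat\Z)g_i$. The identity above becomes
\begin{equation}\label{eq-unfold}
\frac1{\#\Stab_{G(\Q)}(T)}=\sum_i\ \sum_{T'\in G_i\backslash G(\Q)T}\frac{\phi(g_iT')}{\#\Stab_{G_i}(T')}.
\end{equation}
For generic $T$, the left-hand side is $1/\epsilon$. The group $G_i$ and the lattice $V(\Q)\cap g_i^{-1}V(\widehat\Z)$ are those attached to a unimodular matrix in the genus of $A$, so Theorem~\ref{thm-siad} applies to them.

Put $\mu_v^A(f)=\#\{y\in Y_v:Q_y\simeq A\}/\#H^0(\Q_v,M_0)$. The Jacobian formula in Theorem~\ref{thm-siad} gives
\begin{align*}
\int\phi_p&=|c_0|_p\,\Vol(G(\Z_p))\int_{\Sigma_{p,b}}\mu_p^A(f)\,df,\\
\Vol\big(G_i\backslash(\cY_\infty)_X\big)&=|c_0|\,\Vol(G_i\backslash G(\R))\int_{(\Sigma_{\infty,b})_X}\mu_\infty^A(f)\,df.
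\end{align*}
Sum~\eqref{eq-unfold} over generic rational orbits. Bound $\phi$ above by $\prod_{p\leq z}\phi_p$, apply Theorem~\ref{thm-siad}, and then let $z\to\infty$. The factors $|c_0|_v$ cancel. The quantity $\sum_i\Vol(G_i\backslash G(\R))\prod_p\Vol(G(\Z_p))$ is the Tamagawa number of $\on{SO}_A$, which is $2$~\cite{We2}. So the number of pairs $(F,y)$, with $f$ of height less than $X$, with $y\in\Sel^*$ not distinguished, and with $Q_y\simeq A$, is at most
\begin{equation}\label{eq-count}
2\epsilon\int_{(\Sigma_{\infty,b})_X}\mu_\infty^A(f)\,df\ \prod_p\int_{\Sigma_{p,b}}\mu_p^A(f)\,df+o(X^e).
\end{equation}

\smallskip\noindent\emph{Step 3: the sum over $A$.}
For odd $p$, Lemma~\ref{lem-odd} gives $\mu_p^A=\mu_p$. A class $y_\infty\in Y_\infty$ determines a unique $A\in\mathcal A$ with $Q_{y_\infty}\simeq A$ over $\R$. The rational spaces $A$ and $Q_0$ are isometric at every odd prime. By Hilbert reciprocity, a class $y_2\in Y_2$ therefore satisfies $Q_{y_2}\simeq A$ if and only if $w_2(y_2)w_\infty(y_\infty)=1$. For each pair of forms in $\Sigma_{2,b}\times\Sigma_{\infty,b}$, Proposition~\ref{prop-gauss} now gives
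$$\sum_{A\in\mathcal A}\mu_2^A\mu_\infty^A=\tfrac12\,\mu_2\mu_\infty(1+\beta_2\beta_\infty)\leq\tfrac12\,\mu_2\mu_\infty\big(1+8\kappa\,2^{-r}\big).$$
Sum~\eqref{eq-count} over $A$ and divide by~\eqref{eq-forms}. Since $m=\epsilon\prod_v\mu_v$, the mean number of non-distinguished elements of $\Sel^*$ is at most $m(1+8\kappa\,2^{-r})$. Adding the distinguished elements, using Proposition~\ref{prop-dist}, we obtain
$$\Avg_\Sigma\,\#\Sel^*\leq m\big(1+8\kappa\,2^{-r}\big)+\epsilon\,2^{t+1}.$$
Dividing by $m=\epsilon\,2^{r-1}/\kappa$ and applying Lemma~\ref{lem-GW} proves the theorem.
\end{proof}

\subsection{The final step}

\begin{proof}[Proof of Theorems~\ref{thm-rough} and~\ref{thm-tower}]
We have $2^{t+2}+8\leq2^{k+4}$. So the first assertion of Theorem~\ref{thm-tower} follows from Proposition~\ref{prop-descent}, Theorem~\ref{thm-selmer}, and~\eqref{eq-kappa}. The second follows because $\delta_S(K)\geq2$ whenever $K_S\neq KL_S$.

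In the setting of Theorem~\ref{thm-rough}, we have $k\leq\#E$ and $\log h=O(\log^2n)$. Since $R_F$ is maximal, the primes above $p$ correspond to the distinct irreducible factors of $F$ modulo $p$. There are only finitely many irreducible forms over $\F_p$ of each degree, so $s=o(n)$. As $r\geq n/2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-genus}]
The upper bound follows in the same way, with $\kappa=1$. For the lower bound, note that $d\mapsto[\fb_d]$ maps the kernel of the R\'edei map to $\mathcal P_K[2]$. If $\fb_d=(\gamma)$, then $d/\gamma^2$ is a unit. Its class in $\mathcal O_K^\times/\pm\mathcal O_K^{\times2}$ determines $d$, because $K$ has no quadratic subfield. This group has order $2^{r-1}$, so the image of $d\mapsto[\fb_d]$ has order at least $2^{t-(r-1)}$.
\end{proof}

To prove the corollaries, we prescribe $K\otimes\Q_p$ at finitely many primes $p\nmid f_0$. Any field of degree $n$ over $\Q_p$ may be prescribed, since its ring of integers is monogenic. At every other prime, we let $\Sigma_p$ consist of all forms that have $R_F$ maximal and are not evenly ramified. This set is nonempty: it contains the forms that reduce modulo $p$ to an irreducible form if $p\nmid f_0$, and to $y$ times an irreducible form if $p\mid f_0$. The resulting family is admissible.

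\begin{proof}[Proof of Corollary~\ref{cor-transfer}]
For each $p$ ramified in $B$, prescribe $K\otimes\Q_p$ to be the unramified extension of a completion of $B$ that has degree $n$ over $\Q_p$. Take $K$ to be totally real if $B$ is, and totally complex otherwise. At these places, $J_v$ is an inertia group of $G_B$. At all other places, $\Delta_v$ has odd order. So a Galois $2$-extension $B'/\Q$ lies in $L_\varnothing$ if and only if $BB'/B$ is unramified. That is, $L_\varnothing=B_\varnothing$. The numbers $k$ and $h$ depend only on $B$, so the bound $h\cdot2^{2k+4-r}$ in Theorem~\ref{thm-tower} is less than $1$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ozaki}]
Markshaitis~\cite{Ma} proved that the maximal pro-$2$ extension of $\Q$ unramified outside $2$ and $\infty$ has Galois group the free pro-$2$ product of $\Z_2$ and $\Z/2\Z$. So in case (a), we have $P\simeq\Gal(B/\Q)$ for a field $B$ unramified outside $2$ and $\infty$. Every quadratic subfield of $B_\varnothing$ is ramified at $2$. Hence an inertia group at $2$ lies in no maximal subgroup of $\Gal(B_\varnothing/\Q)$, and $2$ is totally ramified in $B_\varnothing$. Thus $B_\varnothing=B$, and Corollary~\ref{cor-transfer} gives (a).

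For (b), it suffices to embed $P$ in a group as in (a) and to take the fixed field of $P$. We adapt a construction of B.~H. and H.~Neumann~\cite{NN}. The commutator subgroup of the wreath product $P\wr(\Z/\#P\,\Z)$ contains the diagonal copy of $P$. Embed this wreath product in a Sylow $2$-subgroup $H$ of a symmetric group. Then $P\subset[H,H]$, and $H$ is generated by involutions $h_1,\dots,h_q$.

In $H\wr(\Z/2^{q+2}\Z)$, let $\sigma$ be the shift. Let $\tau$ be the involution with entry $h_i$ in position $2^i$ for each $i$, and trivial entries elsewhere. Let $\tau_i$ be the shift of $\tau$ that has $h_i$ in position $0$. For $i\neq i'$, the supports of $\tau_i$ and $\tau_{i'}$ meet only in $0$. So $[\tau_i,\tau_{i'}]$ is $[h_i,h_{i'}]$ placed in position $0$. Conjugating by the $\tau_i$, we find that $\langle\sigma,\tau\rangle$ contains a copy of $[H,H]$, and hence of $P$.
\end{proof}

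\begin{proof}[Proof of Corollary~\ref{cor-abelian}]
Write $C=\prod_{i=1}^k\Z/e_i\Z$ with $e_i\geq2$. By Dirichlet's theorem and quadratic reciprocity, there are distinct primes $p_i\equiv1\pmod{2n}$, not dividing $f_0$, that are squares modulo one another. Let $\Lambda_i/\Q_{p_i}$ be unramified of degree $n/e_i$. Prescribe $K\otimes\Q_{p_i}=\Lambda_i(\pi_i)$, where $\pi_i^{e_i}=u_ip_i$ for a unit $u_i$ to be chosen.

Let $\psi_i$ be a Dirichlet character modulo $p_i$ of order $e_i$, written multiplicatively. It is even. By the local description of $L_\varnothing$ in \S\ref{sec-local}, the $\psi_i$ generate the character group of $\Gal(L_\varnothing/\Q)$. So $\Gal(L_\varnothing/\Q)^{\rm ab}\simeq C$.

The ideal $\fb_{p_i}$ has norm $p_i^{n/2}$. For $i'\neq i$, the character $\psi_{i'}$ is trivial on it, because $p_i$ is a square modulo $p_{i'}$ and $e_{i'}\mid n$. The value of $\psi_i$ on $\fb_{p_i}$ is the value of the ramified quadratic character $\psi_i^{e_i/2}$ of $\Q_{p_i}^\times$ at the norm of $\pi_i$, which is $\on{N}_{\Lambda_i/\Q_{p_i}}(-u_ip_i)$. The norm from $\Lambda_i$ is surjective on units, so we can choose $u_i$ to make this value $-1$.

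The R\'edei map is then injective, so $t=0$. By Theorem~\ref{thm-genus}, we have $\mathcal P_K=0$ for a proportion at least $1-12\cdot2^{-r}>0$ of the family.
\end{proof}

\begin{remark}
For the particular family just constructed, $\#\Cl(K)[2]=2^k\,\#\mathcal P_K[2]$. So if we also require $2$ to be unramified, the last step can be deduced from~\cite[Theorem~5]{Sw}, with $4$ in place of $12$. This shortcut relies on the vanishing of $t$, and it does not extend to the higher layers of the tower.
\end{remark}

\end{document}
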